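\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\WF}{\mathcal{WF}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\bV}{\mathbf V}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\p}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Generation by vanishing cycles for an isolated singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the vanishing cycles of an isolated hypersurface singularity split-generate the compact Fukaya category of the Milnor fiber, and are Koszul dual to its wrapped Fukaya category, for every rational singularity, every plane curve singularity except the node, and every surface singularity except the simple elliptic and cusp ones. For curves and surfaces these exceptions are necessary. In the same range, the symplectic variation operator kills no object and its image split-generates the proper objects, and the wrapped Fukaya category is invariant under $\mu$-constant deformation. In each dimension at least three we find singularities that are not log canonical and for which generation fails. The main ingredient is an estimate for the action of the monodromy on gradings, obtained from a Poincar\'e type metric on an orbifold resolution.
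\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We show in this paper that the vanishing cycles of an isolated singularity determine the Fukaya category of its Milnor fiber. The hypothesis is a numerical condition which holds for all rational singularities and is sharp for curves and surfaces.

Let $f:(\C^n,0)\to(\C,0)$, $n\ge2$, have an isolated critical point. Write $M$ for its Milnor fiber, $\rho$ for the monodromy and $V_1,\dots,V_\mu$ for a distinguished collection of vanishing cycles. The topological theory \cite{AGV} rests on three facts. The classes $[V_i]$ form a basis of $H_{n-1}(M)$. A class in $H_{n-1}(M,\p M)$ is determined by its intersection numbers with them. Finally, the variation operator $\mathrm{var}:H_{n-1}(M,\p M)\to H_{n-1}(M)$ is an isomorphism.

Each fact suggests a question about the wrapped Fukaya category $\WF(M)$. An object $X$ is called \emph{proper} if $HW^*(X',X)$ is finite-dimensional for all $X'$. Closed Lagrangians, with any local system of finite rank, are proper. Bae, Cho, Choa and Jeong \cite{BCCJ} lifted $\mathrm{var}$ to a functor
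\[
\cV=\mathrm{Cone}(\mathrm{Id}\to\rho_\sharp):\WF(M)\to\WF(M)
\]
and proved that its values are proper. Do the $V_i$ generate the proper objects? Is every object determined by its Floer cohomology with the $V_i$? In what sense is $\cV$ an isomorphism?

Seidel \cite[Proposition 18.17]{S08} proved that the $V_i$ split-generate the compact Fukaya category when $f$ is weighted homogeneous and the sum of the weights differs from the degree. Keating \cite{Ke} showed that they do not for the surface singularities $T_{p,q,r}$ with $\frac1p+\frac1q+\frac1r\le1$, that is, for the simple elliptic and cusp singularities. Outside the weighted homogeneous case, the answer was known only for particular families.

To state our condition, take a log resolution of $f$ whose total space is allowed to be an orbifold (see Definition \ref{defn:res}). Let $N_i$ and $\nu_i-1$ be the orders of $f$ and of $dz_1\wedge\dots\wedge dz_n$ along the exceptional divisor $E_i$, and put
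\[
\alpha_-=\min_i\frac{\nu_i}{N_i}-1,\qquad \alpha_+=\max_i\frac{\nu_i}{N_i}-1 .
\]

\begin{defn}
We call $f$ \emph{definite} if it has an orbifold resolution with $\alpha_->0$ or with $\alpha_+<0$.
\end{defn}

Put $\bV=V_1\oplus\dots\oplus V_\mu$ and let $\cB=CF^*(\bV,\bV)$ be its $A_\infty$-algebra.

\begin{thm}[See Subsection \ref{subsec:main}]\label{thm:main}
Let $f$ be definite.
\begin{enumerate}
\item The proper objects of $\WF(M)$ are exactly the objects split-generated by $V_1,\dots,V_\mu$. In particular, the vanishing cycles split-generate the compact Fukaya category.
\item The functor $X\mapsto CW^*(X,\bV)$ from $\WF(M)^{op}$ to $\cB$-modules is cohomologically full and faithful.
\item There is an isomorphism $SH^*(M)\cong HH^*(\cB)$.
\item If $\cV(X)=0$, then $X=0$. The image of $\cV$ split-generates the category of proper objects.
\end{enumerate}
\end{thm}

Part (2) is Koszul duality. It says that the endomorphism algebra of a generator of $\WF(M)$ is the derived endomorphism algebra of a finite-dimensional $\cB$-module. Part (4) is the categorical form of the bijectivity of $\mathrm{var}$. At the end of the introduction of \cite{BCCJ} it is asked whether the image of $\cV$ can go beyond the vanishing cycles. For definite $f$, up to direct summands, it cannot.

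\begin{thm}[See Subsection \ref{subsec:definite}]\label{thm:definite}
The following singularities are definite:
\begin{enumerate}
\item all rational singularities, in any dimension;
\item all plane curve singularities other than the node;
\item all surface singularities other than $T_{p,q,r}$ with $\frac1p+\frac1q+\frac1r\le1$.
\end{enumerate}
\end{thm}

The germ $f+u^2+v^2$ is rational for every $f$. Hence Theorem \ref{thm:main} applies to every isolated singularity after two stabilizations.

For the node, $M=T^*S^1$, and changing the local system on the zero section gives an object orthogonal to the vanishing cycle. Together with Keating's theorem, this settles the generation problem in the two lowest dimensions.

\begin{cor}\label{cor:classification}
For $n\le3$, the vanishing cycles split-generate the compact Fukaya category of $M$ if and only if $f$ is not a node of a plane curve, a simple elliptic singularity, or a cusp surface singularity.
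\end{cor}

The exceptions here are the singularities that are log canonical but not rational. One might expect the same dichotomy in all dimensions, but it is false.

\begin{thm}[See Section \ref{sec:example}]\label{thm:example}
Let $n\ge4$, and let $f$ be an isolated singularity with initial form $x_1^{n-2}(x_1^2+\dots+x_n^2)$. Then $f$ is not log canonical, and $M$ contains an exact graded Lagrangian $L\cong S^1\times S^{n-2}$ with $HF^*(V_i,L)=0$ for all $i$.
\end{thm}

We do not know a necessary and sufficient condition for generation when $n\geq4$.

Our next result concerns $\mu$-constant families. In such a family the Milnor fiber of a nearby member embeds in that of the special member. Fern\'andez de Bobadilla and Pe{\l}ka \cite[Section 1.1]{BP} point out that the cobordism between them is not known to be symplectically trivial. We do not prove that it is, but we show that wrapped Floer theory cannot detect it.

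\begin{cor}[See Subsection \ref{subsec:mu}]\label{cor:mu}
Let $f_s$ be a $\mu$-constant holomorphic deformation of a definite singularity $f_0$. For small $s$, Viterbo restriction $\WF(M_{f_0})\to\WF(M_{f_s})$ is an equivalence, and $SH^*(M_{f_0})\cong SH^*(M_{f_s})$.
\end{cor}

Seidel's argument uses the fact that, in the weighted homogeneous case, a power of $\rho$ acts as a non-zero shift. This fails in general. Our replacement is the following estimate, valid for every isolated singularity.

\begin{thm}[See Subsection \ref{subsec:cocores}]\label{thm:degrees}
Fix an orbifold resolution of $f$, a number $\epsilon>0$, an object $X$ and a proper object $X'$. There is a constant $C$ such that for all $k\ge0$ we have $HW^j(X,\rho^kX')=0$ unless
\[
2k(\alpha_--\epsilon)-C\le j\le 2k(\alpha_++\epsilon)+C .
\]
\end{thm}

The proof occupies Sections \ref{sec:metric} and \ref{sec:floer}. We give the complement of $f^{-1}(0)$ a K\"ahler metric of Poincar\'e type. In this metric, parallel transport around a small circle is almost an isometry. The phase of a Lagrangian plane then changes only because the volume form winds around the divisors $E_i$. The resulting rate tends to zero at the boundary of the Milnor fiber. We keep the orbits away from the boundary by subtracting a small multiple of the Liouville field.

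\subsection{Relation to pertinent works}
The idea of deducing split-generation from exact triangles and a shift of grading is Seidel's \cite{S08}. Koszul duality was proved by Etg\"u and Lekili \cite{EL} for surface singularities of types $A$ and $D$, and by Li \cite{Li} for stabilized cusp singularities. Lekili and Ueda \cite[Section 6]{LU} proved Koszul duality and the isomorphism in Theorem \ref{thm:main}(3) for weighted homogeneous singularities under a condition on the weights. They also state the expectation, for invertible polynomials, that the proper objects come from the compact Fukaya category. For related results on plumbings see \cite{JKL}.

The ratios $\nu_i/N_i$ entered Floer theory in McLean's work \cite{Mc} on the fixed point Floer cohomology of $\rho^k$, which was extended in \cite{BP}. Theorem \ref{thm:degrees} is an open string counterpart of McLean's degree bound. We do not use the models of the monodromy built in those papers. Our metric is of the kind introduced by Carlson and Griffiths \cite{CG}, and its bounded geometry goes back to Kobayashi \cite{Ko}. The resolutions of curves and surfaces come from the weighted algorithm of \cite{ABQTW}.

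\subsection{Conventions}
Put $d=n-1$ and $D=f^{-1}(0)$. By finite determinacy we may assume that $f$ is a polynomial. From now on $M$ denotes the completed Milnor fiber. The fibers of $f$ are graded by $\Omega_t=dz_1\wedge\dots\wedge dz_n/df$, and this also grades $\rho$. As a graded symplectomorphism, $\rho$ is isotopic to the product $\tau_{V_1}\cdots\tau_{V_\mu}$ of Dehn twists \cite[Section 16]{S08}.

Lagrangians are exact, graded and spin, and are closed or cylindrical at infinity. The category $\WF(M)$ is defined over $\C$ and is closed under cones and direct summands. A graded Lagrangian plane $\Lambda$ has a phase $\vartheta(\Lambda)\in\R$ lifting $\frac1\pi\arg\Omega_t(\Lambda)$. The shift $[1]$ lowers phases by $1$. The degree of an intersection point in $CF^*(L_0,L_1)$ differs from $\vartheta_{L_1}-\vartheta_{L_0}$ by at most $d$.

\section{Orbifold resolutions of an isolated singularity}

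\subsection{Definition}
\begin{defn}\label{defn:res}
An \emph{orbifold resolution} of $f$ is a proper holomorphic map $\pi:Y\to U$ from a complex orbifold to a neighborhood of $0$, which is an isomorphism over $U\setminus\{0\}$ and has the following properties.
\begin{enumerate}
\item The set $\pi^{-1}(0)$ is a divisor $E_1\cup\dots\cup E_r$. Together with the strict transform $E_0$ of $D$, it has simple normal crossings in the orbifold charts.
\item There are numbers $w_i>0$ and Hermitian norms on the canonical sections $s_i$ of $\mathcal O(E_i)$ such that $\ii\p\bar\p\sum_{i\ge1}w_i\log\|s_i\|^2$ extends to a K\"ahler form $\omega_0$ on $Y$.
\end{enumerate}
\end{defn}

We extend the notation of the introduction by $N_0=\nu_0=1$. We shrink $U$ whenever convenient.

Condition (2) holds if $\pi$ is a sequence of ordinary or weighted blow-ups with smooth centers over $0$. Indeed, suppose that $\varphi$ is a potential as in (2), or that $\varphi=|z|^2$ at the first step. Let $b:Y'\to Y$ be the next blow-up, with exceptional divisor $E'=\{s'=0\}$. Choose a norm for which $\mathcal O(-E')$ is positively curved along the fibers of $E'$ over the center. Then
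\[
C\,b^*\varphi+\log\|s'\|^2+C'\|s'\|^2
\]
is a potential on $Y'$. To see this, take $C$ large to get positivity on $TE'$. Then take $C'$ large to get positivity on $TY'$ near $E'$, and enlarge $C$ again to get it elsewhere.

\subsection{Proof of Theorem \ref{thm:definite}}\label{subsec:definite}
Suppose first that $D$ has a rational singularity. Being Gorenstein, it is canonical. By inversion of adjunction \cite[Theorem 5.50]{KM}, the pair $(\C^n,D)$ is purely log terminal. So $\nu_i>N_i$ for all $i\ge1$ on any log resolution, that is, $\alpha_->0$.

It remains to treat curves other than the node, and surfaces that are neither simple nor of type $T_{p,q,r}$. We construct a resolution with $\nu_i<N_i$ for all $i\ge1$.

\emph{Step 1: the first blow-up.}
We need coordinates and positive weights whose sum $\nu$ is less than the weighted order $N$ of $f$. For a curve of multiplicity at least $3$, use $(1,1)$. For $x^2+y^k$ with $k\ge3$, use weights proportional to $(k,2)$. For a surface, Arnold's classification \cite[Volume I, Section 16]{AGV} gives coordinates in which $f$ has one of the following forms.
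\[
\begin{array}{l|c|c|c}
f&\text{weights of }x,y,z&\nu&N\\ \hline
c\,x^2z+(\text{a cubic form in }x,y)+(\text{order}\ge4)&(9,8,6)&23&\ge24\\
z^2+x^3(ax+by)+(\text{order}\ge5\text{ in }x,y)&(8,6,15)&29&30\\
z^2+x^3+xy^5a(y)+y^7b(y)&(14,6,21)&41&42
\end{array}
\]
The first row covers multiplicity at least $4$, and multiplicity $3$ when the tangent cubic has a singularity other than a node. Blow up the origin with the indicated weights.

\emph{Step 2: the remaining blow-ups.}
We apply \cite[Theorem 1.4.1]{ABQTW} to the strict transform $\{g=0\}$ and the exceptional divisor. It yields a finite sequence of weighted blow-ups of smooth Deligne--Mumford stacks. The exceptional divisor has simple normal crossings throughout, and at the end the strict transform is smooth and transverse to it.

We need the shape of the centers \cite[Sections 3 and 4]{ABQTW}. Each one lies in the locus where $g$ has logarithmic order at least $2$, that is, where $\{g=0\}$ is not smooth and transverse to the exceptional divisor. Locally it is
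\[
(x_1^{m_1},\dots,x_k^{m_k},y_1^{b_1},\dots,y_l^{b_l}),\qquad m_1\le\dots\le m_k .
\]
Here the $y_j$ are equations of exceptional divisors $E_j$, and the $x_i$ are further coordinates, independent of the equations of all exceptional divisors. If $k>0$, then $m_1$ is the logarithmic order of $g$, so $m_i\ge2$ for all $i$. The monomial valuation with $v(x_i)=1/m_i$ and $v(y_j)=1/b_j$ satisfies $v(g)\ge1$. The order along the new exceptional divisor is $cv$ for some $c>0$.

Since the singularity is isolated, the center lies in the exceptional divisor. Hence $l\ge1$ and $k\le n-1\le2$, which gives $\sum1/m_i\le1$. For the new divisor we obtain
\[
\nu-N=c\Big(\sum_{i=1}^k\frac1{m_i}-v(g)+\sum_{j=1}^l\frac{\nu_j-N_j}{b_j}\Big)<0
\]
by induction. Thus $\alpha_+<0$. \qed

\section{Monodromy in a Poincar\'e type metric}\label{sec:metric}

In this section $f$ is any isolated singularity, with a fixed orbifold resolution.

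\subsection{The metric}
Put $\ell_i=-\log\|s_i\|^2$ for $0\le i\le r$. We choose the norm of $s_0$ so that
\[
\ell:=\sum_{i=0}^rN_i\ell_i=-\log|f|^2+\text{const},
\]
and we put $\ell'=\ell-\ell_0$. On $U\setminus D$ define
\[
\Psi=-\sum_{i\ge1}w_i\ell_i-\sum_{i\ge0}\log\ell_i,\qquad
\lambda=\tfrac{\ii}2(\bar\p-\p)\Psi,\qquad \omega=d\lambda .
\]
Then
\begin{equation}\label{eq:omega}
\omega=\omega_0+\ii\sum_{i\ge0}\Big(\frac{\p\ell_i\wedge\bar\p\ell_i}{\ell_i^2}-\frac{\p\bar\p\ell_i}{\ell_i}\Big).
\end{equation}
The forms $\p\bar\p\ell_i$ are smooth on $Y$. After multiplying the norms by small constants, all $\ell_i$ are so large that the terms $\p\bar\p\ell_i/\ell_i$ have total size at most $\omega_0/2$. So $\omega$ is K\"ahler. Inner products below refer to $\omega$.

Cover $Y$ by finitely many relatively compact orbifold charts. In a chart, let $I$ index the divisors that meet it, and choose coordinates $u_j$ such that $E_i=\{u_i=0\}$ for $i\in I$. We use the frame
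\[
e_i=\ell_iu_i\p_{u_i}\quad(i\in I),\qquad e_j=\p_{u_j}\quad(j\notin I)
\]
and its dual coframe $e^j$. Call a function \emph{tame} if it is bounded together with all its iterated derivatives along the $e_j$ and $\bar e_j$. A tensor is tame if its coefficients in this frame are.

For $i\in I$ the function $\ell_i+\log|u_i|^2$ is smooth. For the other divisors $\ell_i$ itself is smooth. It follows that smooth functions and forms on $Y$ are tame, as are $1/\ell_i$, $1/\ell$, $\ell_i/\ell$, $\p\ell_i/\ell_i$ and the brackets of the frame. All constants in $O(\cdot)$ are uniform over the charts.

\begin{lemma}\label{lem:gram}
The metric and its inverse are tame, and for $0\le i,j\le r$,
\[
\langle\p\ell_i,\p\ell_j\rangle=\delta_{ij}\ell_i^2+O(\min(\ell_i,\ell_j)).
\]
\end{lemma}
\begin{proof}
The metric is tame by \eqref{eq:omega}. For $i\in I$ we have $\p\ell_i=-\ell_ie^i+\beta_i$ with $\beta_i$ smooth on $Y$. Since $\omega\ge\omega_0/2+\ii\sum\p\ell_i\wedge\bar\p\ell_i/\ell_i^2$, the metric is uniformly positive in our frame. So its inverse is tame.

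If $j\in I$, a smooth form evaluated on $e_j$ is $O(\ell_j|u_j|)$, and hence $O(1/\ell_j)$. Thus \eqref{eq:omega} gives $\langle e_j,e_k\rangle=\delta_{jk}+O(1/\ell_j)$ for all $k$. The inverse matrix is bounded, so also $\langle e^j,e^k\rangle=\delta_{jk}+O(1/\ell_j)$.

It follows that $\langle\beta,\p\ell_j\rangle=O(1)$ for every smooth $(1,0)$-form $\beta$ and every $j$. This proves the claim if $i\notin I$ or $j\notin I$. For $i,j\in I$ it remains to note that $\langle e^i,e^j\rangle=\delta_{ij}+O(1/\max(\ell_i,\ell_j))$.
\end{proof}

From now on $\ell$ is large, that is, $|f|$ is small. For a $(1,0)$-form $\beta$, let $\beta^\sharp$ be the $(1,0)$-vector with $\alpha(\beta^\sharp)=\langle\alpha,\beta\rangle$. A subscript $v$ denotes orthogonal projection to the fibers of $f$. Since $d\log f=-\p\ell$, the vector $\xi=-(\p\ell)^\sharp/|\p\ell|^2$ is orthogonal to the fibers and satisfies $\xi(\log f)=1$. We consider three real vector fields:
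\[
\Theta=2\Re(\ii\,\xi),\qquad Z=\Re\,(\p\Psi)_v^\sharp,\qquad R=\Re\big(\ii\,(\p\ell_0)_v^\sharp\big).
\]
Here $\Theta$ generates symplectic parallel transport around the circles $|t|=\text{const}$, and $Z$ is the Liouville field of the fibers. The field $R$ is a constant multiple of the fiberwise Hamiltonian field of $\ell_0$, and $\lambda(R)$ has the sign of $Z\ell_0$. Put
\[
p_i=\frac{N_i^2\ell_i^2}{\sum_{j\ge0}N_j^2\ell_j^2}.
\]
The $p_i$ sum to $1$. Their denominator lies between $\ell^2/(r+1)$ and $\ell^2$.

\begin{lemma}\label{lem:fields}
The fields $\ell\,\Theta$, $Z/\ell$ and $R/\ell$ are tame. Moreover:
\begin{enumerate}
\item $\p\ell_i(\Theta)=-\ii\,p_i/N_i+O(1/\ell)$ for $i\ge0$.
\item $\p\ell_j(R)=-\frac{\ii}2p_0N_j\ell_j^2+O(\ell)$ for $j\ge1$.
\item For each $\eta\in(0,1)$ there are $c_\eta,C_\eta>0$ such that $Z\ell_0\ge c_\eta\ell'^2$ wherever $\ell_0\ge\eta\ell$ and $\ell'\ge C_\eta$.
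\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:gram},
\[
\langle\p\ell_i,\p\ell\rangle=N_i\ell_i^2+O(\ell_i),\qquad|\p\ell|^2=\sum N_j^2\ell_j^2+O(\ell).
\]
This gives (1). It also gives the tameness, because $\p\ell_i/\ell$ and $\p\Psi/\ell$ are tame and $|\p\ell|/\ell$ is bounded below. For $j\ge1$ we get
\[
\langle\p\ell_j,\p\ell_0\rangle_v=\langle\p\ell_j,\p\ell_0\rangle-\frac{\langle\p\ell_j,\p\ell\rangle\langle\p\ell,\p\ell_0\rangle}{|\p\ell|^2}=-p_0N_j\ell_j^2+O(\ell_j),
\]
which gives (2). On a fiber we have $\p\ell_0=-\p\ell'$, so $|\p\ell_0|_v^2=O(\ell'^2)$. Therefore
\[
Z\ell_0=\Re\langle\p\ell_0,\p\Psi\rangle_v=p_0\sum_{j\ge1}w_jN_j\ell_j^2+O(\ell')+O(\ell'^2/\ell_0).
\]
If $\ell_0\ge\eta\ell$, then $p_0\ge\eta^2$ and $\ell'^2/\ell_0\le\ell'/\eta$. This proves (3).
\end{proof}

\subsection{The change of phase}
For a vector field $W$, let $\|W\|_1$ be the pointwise maximum of its coefficients and their first derivatives in our frame.

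\begin{lemma}\label{lem:phase}
Let $W$ be a real vector field whose flow maps fibers of $f$ to fibers, conformally symplectically. If $\Lambda_s$ is a Lagrangian plane in a fiber, carried by this flow, then
\[
\frac d{ds}\arg\Omega_t(\Lambda_s)=-\sum_{i\ge1}(\nu_i-N_i)\Im\p\ell_i(W)+O(\|W\|_1).
\]
\end{lemma}
\begin{proof}
On the fibers, $\Omega_t=f^{-1}\iota_\xi(dz_1\wedge\dots\wedge dz_n)$. In a chart this equals $hF\sigma$, where $h$ is a positive function and
\[
F=\prod_{i\in I}u_i^{\nu_i-N_i},\qquad\sigma=(\text{holomorphic unit})\cdot\iota_{\ell\xi}\bigwedge_je^j .
\]
The form $\sigma$ is tame. Its restriction to the fibers has norm bounded below, since $\ell\xi$ is orthogonal to them and has length comparable to $1$.

Let $v_s$ be a real $d$-vector spanning $\Lambda_s$ and carried by the flow. As $\Lambda_s$ is Lagrangian, $|\sigma(v_s)|\ge c|v_s|$ for a uniform $c>0$. On the other hand,
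\[
\tfrac d{ds}\sigma(v_s)=(\mathcal L_W\sigma)(v_s)=O(\|W\|_1|v_s|).
\]
So $\sigma$ contributes $O(\|W\|_1)$ to the derivative of the argument. Finally,
\[
W\log F=-\sum_{i\ge1}(\nu_i-N_i)\p\ell_i(W)+O(\|W\|_1),
\]
because $\nu_0=N_0$ and $\p\ell_i+du_i/u_i$ is smooth for $i\in I$, while $\p\ell_i$ is smooth for the other divisors.
\end{proof}

\subsection{Comparison with the Milnor fibration}
Fix $\eta\in(0,1)$ and put
\[
P_t=f^{-1}(t)\cap\{\ell_0\le\eta\ell\}.
\]
On $P_t$ we have $\ell'\ge(1-\eta)\ell$. So for small $t\ne0$ it is compact, and it shrinks to the origin as $t\to0$. By Lemma \ref{lem:fields}(3), $(P_t,\lambda)$ is a Liouville domain.

\begin{lemma}\label{lem:compare}
For small $\delta$, the family $(P_t,\lambda)_{|t|=\delta}$ is homotopic to the Milnor fibration through families of Liouville domains graded by $\Omega_t$.
\end{lemma}
\begin{proof}
The function $\Psi'=\Psi+\log\ell_0$ is negative, smooth and strictly plurisubharmonic on $U\setminus\{0\}$. It tends to $-\infty$ at the origin.

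We claim that every point of $D\setminus\{0\}$ near the origin has a vector tangent to $D$ on which $d\Psi'$ and $d|z|^2$ are both positive. Blow up $E_0$ until the maximal ideal of the origin and the equations of the $E_i$, $i\geq1$, become monomial. Choose local coordinates centered at a point over $0$, with exceptional divisor $u_1\cdots u_k=0$. Each of the functions $-\ell_i$ $(i\ge1)$ and $\log|z|^2$ has the form
\[
\sum_{j\le k}m_j\log|u_j|^2+(\text{smooth}),\qquad m_j\ge0 .
\]
All $m_j$ are positive for $\log|z|^2$ and for $-\sum_{i\ge1}\ell_i$. Hence the field $\Re\sum_{j\le k}u_j\p_{u_j}$ has the required property near that point. The claim follows by compactness.

Choose a Milnor ball $B$ on which the claim holds and $\ell'\ge C_\eta$. For $s\in[0,1]$, the function $\Psi'_s=(1-s)\Psi'+s|z|^2$ has no critical points on $D\cap B\setminus\{0\}$. Choose levels $c(s)$, smooth in $s$ and slightly below $\min_{\p B}\Psi'_s$, so that the hypersurfaces $\{\Psi'_s=c(s)\}$ enclose the origin and stay in one compact set $A\subset\operatorname{int}B\setminus\{0\}$. Equip
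\[
M_{s,t}=f^{-1}(t)\cap B\cap\{\Psi'_s\le c(s)\}
\]
with the Liouville form of the potential $\Psi_s=(1-s)(\Psi+\log\ell)+s|z|^2$. This potential is strictly plurisubharmonic on the fiber, where $\ell$ is constant. We have
\[
\Psi_s-\Psi'_s=-(1-s)\log(1-\ell'/\ell),
\]
which tends to zero with all fiberwise derivatives on $A$ as $t\to0$. So the Liouville field points outward along $\p M_{s,t}$ for all $s$, once $t$ is small.

For $s=1$ we get the Milnor fibration. For $s=0$ the Liouville form is $\lambda$, and $M_{0,t}$ contains $P_t$ in its interior. By Lemma \ref{lem:fields}(3), $Z\ell_0>0$ on their difference. The difference is therefore a collar swept out by the Liouville flow, and we can shrink $M_{0,t}$ to $P_t$.
\end{proof}

\subsection{A contracting representative of the monodromy}

\begin{prop}\label{prop:dynamics}
Let $\epsilon>0$. There are a Liouville domain $P$ with completion $M$ and a graded conformally symplectic diffeomorphism $\phi$ of $M$ with the following properties.
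\begin{enumerate}
\item For every Lagrangian $L$ and every $k\in\Z$, we have $\phi^k(L)\cong\rho^k(L)$ in $\WF(M)$.
\item We have $\phi(P)\subset P$. For every graded Lagrangian plane $\Lambda$ at a point of $P$,
\[
2(\alpha_--\epsilon)\le\vartheta(\phi\Lambda)-\vartheta(\Lambda)\le2(\alpha_++\epsilon).
\]
\item If $\alpha_->0$, then $HW^*(L,L')$ is bounded above in degree for all Lagrangians $L,L'$. If $\alpha_+<0$, it is bounded below.
\end{enumerate}
\end{prop}
\begin{proof}
We first choose $\eta$ small, and then $\delta$ small. On $\{|f|=\delta\}$ the function $\ell$ is a large constant. Put
\[
\kappa=\ell^{-5/2},\qquad W=\Theta-\kappa Z,\qquad P=P_\delta .
\]

\emph{Step 1: the flow of $W$.}
Along $\p P_t$, Lemma \ref{lem:fields} gives $\Theta\ell_0=O(1/\ell)$ and $\kappa Z\ell_0\ge c_\eta(1-\eta)^2\ell^{-1/2}$. So $W\ell_0<0$ there. Hence the flow of $W$ defines embeddings $\phi_\theta:P\to P_{\delta e^{\ii\theta}}$ for all $\theta\ge0$. On the fibers, $\mathcal L_\Theta\lambda$ is exact and $\mathcal L_Z\lambda=\lambda$. Therefore $\phi_\theta^*\lambda-e^{-\kappa\theta}\lambda$ is exact.

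By Lemma \ref{lem:fields}, $\|W\|_1=O(1/\ell)$ and $\p\ell_i(\kappa Z)=O(\ell^{-1/2})$. Lemma \ref{lem:phase} now gives
\begin{equation}\label{eq:rate}
\frac d{d\theta}\arg\Omega_t(\Lambda_\theta)=\sum_{i\ge1}p_i\Big(\frac{\nu_i}{N_i}-1\Big)+O(\ell^{-1/2}).
\end{equation}
On $P_t$ we have $p_0\le(r+1)\eta^2$. So \eqref{eq:rate} lies in $[\alpha_--\epsilon,\alpha_++\epsilon]$ when $\eta$ and $\delta$ are small. Integrating over $[0,2\pi]$ proves (2) for $\phi=\phi_{2\pi}$.

\emph{Step 2: extension to $M$.}
Call an exact symplectomorphism of completions a Liouville isomorphism if it preserves the Liouville forms outside a compact set. By Moser's argument \cite[Section 11.2]{CE}, there is a smooth family of Liouville isomorphisms $\iota_\theta:\widehat P_{\delta e^{\ii\theta}}\to\widehat P$ with $\iota_0=\mathrm{id}$. The monodromy of the family is $\rho'=\iota_{2\pi}^{-1}$. By Lemma \ref{lem:compare}, we can identify $\widehat P$ with $M$ so that $\rho'$ is isotopic to $\rho$ through graded Liouville isomorphisms.

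Write $Z^s$ for the Liouville flow. The maps $\iota_\theta Z^{\kappa\theta}\phi_\theta:P\to M$ form an isotopy of exact symplectic embeddings which starts at the inclusion. Extend it to a compactly supported Hamiltonian isotopy $\psi_\theta$. Then
\[
\phi=Z^{-2\pi\kappa}\circ\rho'\circ\psi_{2\pi}
\]
extends $\phi_{2\pi}$ to $M$. Isotopies through exact cylindrical Lagrangians do not change objects of $\WF(M)$ up to isomorphism. This proves (1).

\emph{Step 3: Reeb chords.}
The field $R$ is a positive multiple of the Reeb field along $\p P$. By Lemmas \ref{lem:fields} and \ref{lem:phase}, the flow of $\ell^{-2}R$ changes $\arg\Omega_t$ at the rate
\begin{equation}\label{eq:reeb}
\frac{p_0}2\sum_{j\ge1}(\nu_j-N_j)N_j\frac{\ell_j^2}{\ell^2}+O(1/\ell).
\end{equation}
On $\p P$ we have $p_0\ge\eta^2$ and $\sum_{j\geq1}N_j\ell_j=(1-\eta)\ell$. So for small $\delta$ the rate \eqref{eq:reeb} is uniformly positive if $\alpha_->0$, and uniformly negative if $\alpha_+<0$.

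Arrange that $L$ and $L'$ are cylindrical outside $P$ and that their Reeb chords are non-degenerate. The complex $CW^*(L,L')$ is generated by these chords and finitely many other points. Up to a bounded error, the degree of a chord is minus the change in phase of $TL=T\p L\oplus\R Z$ along it. Replacing this plane by $T\p L\oplus\R R$ changes phases by a bounded amount. The transport of the latter plane depends only on the characteristic foliation of $\p P$, so it may be computed with the flow of $R$. Thus there are $c,C>0$ such that a chord of length $T$ has degree at most $C-cT$ in the first case, and at least $cT-C$ in the second. This proves (3).
\end{proof}

\section{Action of the monodromy on the wrapped Fukaya category}\label{sec:floer}

We write $\hom$ for morphism complexes in $\WF(M)$, and $\langle\bV\rangle$ for the subcategory split-generated by the vanishing cycles.

For a Lagrangian sphere $V$, the twist functor
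\[
T_V(X)=\mathrm{Cone}(\hom(V,X)\otimes V\to X)
\]
is an autoequivalence. Seidel's exact triangle says that $T_V(L)\cong\tau_V(L)$ for every Lagrangian $L$ \cite[Corollary 17.17]{S08}. For Lagrangians with cylindrical ends, see also the proof by cobordisms in \cite{MW}, which applies in $\WF(M)$ by \cite{Bo}.

Put $T=T_{V_1}\cdots T_{V_\mu}$. Then $T^k(L)\cong\rho^k(L)$ for all Lagrangians $L$ and all $k\in\Z$. For every object $X$ there is a morphism $X\to TX$ whose cone lies in $\langle\bV\rangle$. Below, $F$ denotes either of the autoequivalences $T$ and $\rho_\sharp$.

\subsection{Resolution by cocores}\label{subsec:cocores}
Fix $\epsilon$, $P$ and $\phi$ as in Proposition \ref{prop:dynamics}. Choose a Weinstein structure on $M$ built from standard handles, whose Liouville form differs from $\lambda$ by the differential of a compactly supported function \cite[Chapter 12]{CE}. After conjugating by the Liouville flow of $\lambda$, we may assume that its skeleton lies in the interior of $P$. Let $\Delta_1,\dots,\Delta_m$ be the stable manifolds of the critical points of index $d$, and let $K_1,\dots,K_m$ be the cocores. We fix gradings on all of them.

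The cocores generate $\WF(M)$ \cite{CDGG,GPS}. We use the more precise statement that is established in the proof; see \cite[Theorem 1.1, Remark 1.3 and Section 1.2]{CDGG}.

\begin{quote}
Suppose that $L$ meets the skeleton transversally, in finitely many points $a\in\bigcup\Delta_i$. Then $L$ is isomorphic to a twisted complex with one term $K_a$ for each $a$. For $a\in\Delta_i$, the Lagrangian plane $K_a$ is obtained by sliding $K_i$ along $\Delta_i$ to $a$, transversally to $\Delta_i$. Up to a fixed shift, it is graded so that the surgery of $L$ and $K_a$ at $a$ is graded.
\end{quote}

The last sentence says that $a$ has a fixed degree as an intersection point of $L$ and $K_a$. Also, sliding does not change the degree of the intersection with $\Delta_i$. Hence
\begin{equation}\label{eq:shift}
K_a\cong K_i[j],\qquad j=\vartheta_{\Delta_i}(a)-\vartheta_L(a)+O(1),
\end{equation}
with an error independent of $L$ and $a$.

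\begin{lemma}\label{lem:core}
The phase function of $\Delta_i$ is bounded.
\end{lemma}
\begin{proof}
The manifold $\Delta_i$ is invariant under the Liouville flow of the Weinstein structure, and every point of it flows to the critical point. So it suffices to show that this flow changes phases by a bounded amount along trajectories in the skeleton.

A trajectory crosses each handle at most once and spends a bounded time outside the handles. Inside a standard handle the flow is linear and preserves a constant field of Lagrangian planes, whose phase is bounded. If two Lagrangian planes are carried by the same flow, their Maslov index is constant, so the difference of their phases varies by at most $2d$. The lemma follows.
\end{proof}

\begin{prop}\label{prop:cones}
There is a constant $C$ such that, for all $k\ge0$ and all $i$, the object $F^{-k}K_i$ is an iterated cone of objects $K_l[j]$ with
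\[
2k(\alpha_--\epsilon)-C\le j\le2k(\alpha_++\epsilon)+C .
\]
\end{prop}
\begin{proof}
The object is isomorphic to $L=\phi^{-k}(K_i)$. If $a\in L\cap P$, then the points $a,\phi(a),\dots,\phi^k(a)$ all lie in $P$. The last of them lies in the compact set $K_i\cap P$, on which $\vartheta_{K_i}$ is bounded. By Proposition \ref{prop:dynamics}(2), $-\vartheta_L(a)$ lies within a bounded distance of the interval $[2k(\alpha_--\epsilon),2k(\alpha_++\epsilon)]$. This persists after a $C^1$-small perturbation making $L$ transverse to the skeleton. Now apply \eqref{eq:shift} and Lemma \ref{lem:core}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degrees}]
The object $X$ is a summand of an iterated cone of shifted cocores. By Proposition \ref{prop:cones}, $F^{-k}X$ is a summand of an iterated cone of objects $K_l[j]$ with $j$ in the stated range, for a constant depending on $X$. Since $X'$ is proper, the cohomology of $\hom(K_l[j],X')$ lies in degrees $j+O(1)$. This bounds the degrees of $\hom(F^{-k}X,X')\simeq\hom(X,F^kX')$, for both choices of $F$.
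\end{proof}

\begin{cor}\label{cor:vanish}
Let $f$ be definite. Fix objects $X,X'$ and an integer $j$. For all sufficiently large $k$:
\begin{enumerate}
\item $H^j\hom(F^{-k}X,X')=0$, provided that $X'$ is proper;
\item $H^j\hom(X',F^{-k}X)=0$.
\end{enumerate}
\end{cor}
\begin{proof}
Choose $\epsilon$ so that $[\alpha_--\epsilon,\alpha_++\epsilon]$ does not contain $0$. Part (1) follows from the proof just given.

For (2), suppose that $\alpha_->0$. By Proposition \ref{prop:dynamics}(3), the cohomology of $\hom(X',K_l)$ is bounded above. The object $F^{-k}X$ is built from objects $K_l[j']$ with $j'\ge2k(\alpha_--\epsilon)-C$. So the top degree of $H^*\hom(X',F^{-k}X)$ tends to $-\infty$. If $\alpha_+<0$, the bottom degree tends to $+\infty$ for the same reason.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{subsec:main}
For an object $X$, put $X_k=T^{-k}X$. We have morphisms
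\[
\cdots\to X_2\to X_1\to X_0=X
\]
whose cones lie in $\langle\bV\rangle$. By the octahedral axiom, so does the cone of $X_k\to X$.

\emph{Proof of (1).}
Objects of $\langle\bV\rangle$ are proper. Conversely, let $X$ be proper. By Corollary \ref{cor:vanish}(1), the morphism $X_k\to X$ is zero for large $k$. Then $X$ is a direct summand of its cone, so $X\in\langle\bV\rangle$.

\emph{Proof of (2).}
Write $h_X=\hom(X,\bV)$. Fix $X'$, and let $Q(X)$ be the cone of the map
\[
\hom(X',X)\to\hom_\cB(h_X,h_{X'}).
\]
We must show that $Q(X)$ is acyclic. By the Yoneda lemma this holds for $X\in\langle\bV\rangle$. For general $X$, it follows that all the maps $Q(X_{k+1})\to Q(X_k)$ are quasi-isomorphisms.

By Corollary \ref{cor:vanish}(1), the direct limit of the groups $H^j(h_{X_k})$ is zero for each $j$. So the mapping telescope of the modules $h_{X_k}$ is acyclic, and the Milnor sequence gives
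\[
\varprojlim_kH^j\hom_\cB(h_{X_k},h_{X'})=0 .
\]
Apply Corollary \ref{cor:vanish}(2) in degrees $j$ and $j+1$. It shows that, for large $k$, the $k$-th term of this inverse system maps isomorphically to $H^jQ(X_k)$. Hence the inverse limit equals $H^jQ(X)$, which therefore vanishes.

\emph{Proof of (3).}
Abbreviate $\WF(M)$ to $\mathcal W$, and regard $h$ as a bimodule over $\mathcal W$ and $\cB$. By (2), the diagonal bimodule of $\mathcal W$ is $\hom_\cB(h,h)$. By the Yoneda lemma, the diagonal bimodule of $\cB$ is $\hom_{\mathcal W}(h,h)$. By adjunction, $HH^*(\mathcal W)$ and $HH^*(\cB)$ are then both the cohomology of the bimodule endomorphisms of $h$. Finally, $SH^*(M)\cong HH^*(\mathcal W)$ because $M$ is Weinstein \cite{Ga,CDGG}.

\emph{Proof of (4).}
If $\cV(X)=0$, then $X\cong\rho_\sharp X$. Hence
\[
H^0\hom(X,X)\cong H^0\hom(X,\rho_\sharp^{-k}X)
\]
for all $k$. By Corollary \ref{cor:vanish}(2) this group is zero, so $X=0$.

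The values of $\cV$ are proper by \cite[Theorem 1.3]{BCCJ}. Let $X$ be proper. The natural transformation defining $\cV$ gives morphisms $\rho_\sharp^{-j}X\to\rho_\sharp^{-j+1}X$ with cones $\cV(\rho_\sharp^{-j}X)$. Their composite $\rho_\sharp^{-k}X\to X$ is zero for large $k$, by Corollary \ref{cor:vanish}(1). So $X$ is a summand of an iterated cone of the objects $\cV(\rho_\sharp^{-j}X)$, $1\le j\le k$. \qed

\subsection{Proof of Corollary \ref{cor:mu}}\label{subsec:mu}
Let $B$ be a Milnor ball for $f_0$. For small $s$, the function $f_s$ has a single critical point in $B$, because $\mu$ is constant. We take this point to be the origin, and choose a Milnor ball $B'\subset B$ for $f_s$.

For small $t\ne0$, the domain $f_s^{-1}(t)\cap B$ is deformation equivalent to the Milnor fiber of $f_0$. It contains the Milnor fiber $M'=f_s^{-1}(t)\cap B'$ of $f_s$. The function $|z|^2$, slightly perturbed, makes the complement of $M'$ a Weinstein cobordism. By \cite[Section 11]{GPS}, Viterbo restriction is the quotient by the cocores of this cobordism.

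A small Morsification of $f_s$ is also a Morsification of $f_0$, and its $\mu$ vanishing cycles can be taken in $M'$. They are then disjoint from the cocores of the cobordism. By Theorem \ref{thm:main}(2), these cocores are zero objects. So Viterbo restriction is an equivalence. Taking Hochschild cohomology gives the statement about $SH^*$. \qed

\section{A Lagrangian orthogonal to the vanishing cycles}\label{sec:example}

In this section we prove Theorem \ref{thm:example}. Let $n\ge4$ and
\[
g=x_1^{n-2}(x_1^2+\dots+x_n^2).
\]
Isolated singularities $f$ with initial form $g$ exist: by Bertini's theorem one can add a general form of degree $n+1$. For the weights $(1+\epsilon,1,\dots,1)$ with $\epsilon>0$ small, the order of $f$ is $n+(n-2)\epsilon$. This exceeds the sum $n+\epsilon$ of the weights, so $f$ is not log canonical.

\subsection{Construction of the Lagrangian}
On $\{x_1\ne0\}$ put $y=(x_2,\dots,x_n)/x_1$ and $q=\sum y_j^2$, so that $g=x_1^n(1+q)$. Fix a branch of $\sqrt q$ on $\C\setminus[0,\infty)$. Let $\gamma$ be an embedded loop in this region which encloses $-1$. For $|t|=1$ define
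\[
L_t=\{\,g=t,\ \ q\in\gamma,\ \ y\in\sqrt q\cdot S^{n-2}\,\},
\]
where $S^{n-2}\subset\R^{n-1}$ is the unit sphere. The coordinate $x_1$ runs over a connected $n$-fold cover of $\gamma$, so $L_t\cong S^1\times S^{n-2}$. We have $L_{e^{\ii\theta}}=e^{\ii\theta/n}L_1$. After a full turn, this rotates the $S^1$ factor of $L_1$.

The standard Liouville form $\sum|x_j|^2d\arg x_j$ restricts on $L_t$ to the pull-back of the form
\[
|1+q|^{-2/n}\Big(\frac{|q|}2\,d\arg q-\frac{1+|q|}n\,d\arg(1+q)\Big)
\]
on $\gamma$. So $L_t$ is Lagrangian. The integral of this form is negative when $\gamma$ is a small circle around $-1$. When $\gamma$ is close to the boundary of a disc of large radius $b$ slit along $[0,b]$, the integral is asymptotic to $2\pi(\frac12-\frac1n)b^{1-2/n}$, which is positive. By continuity we can choose $\gamma$ so that the integral vanishes. Then every $L_t$ is exact.

The volume form of the fiber is a constant multiple of $dy/(1+q)$. On $L_t$ it is a constant multiple of
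\[
q^{(n-3)/2}\,\frac{dq}{1+q}\wedge\mathrm{vol}_{S^{n-2}} .
\]
The argument of this form has winding number zero along $\gamma$. So $L_t$ can be graded.

\begin{lemma}\label{lem:sections}
Let $\mathcal M$ be the space of holomorphic maps $u$ from the closed unit disc to $\C^n$ such that $g(u(t))=t$, and $u(t)\in L_t$ for $|t|=1$. Then $\mathcal M$ is regular, and evaluation at $1$ is a diffeomorphism $\mathcal M\to L_1$.
\end{lemma}
\begin{proof}
The function $g$ vanishes to order $n-2\ge2$ along $\{x_1=0\}$, while $g\circ u$ has only a simple zero. So $x_1\circ u$ has no zeros. Then $1+q(u(t))=t\,x_1(u(t))^{-n}$ is holomorphic, with a single simple zero at $0$.

By the argument principle, $q\circ u$ is a biholomorphism onto the disc bounded by $\gamma$, sending $0$ to $-1$. The map $v=y/\sqrt q$ is holomorphic with real boundary values, hence constant. Finally, $x_1\circ u$ is one of the $n$ roots of $t/(1+q)$. Conversely, all these choices give elements of $\mathcal M$, and they correspond bijectively to the points $u(1)\in L_1$.

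Use the coordinates $(x_1,q,v)$, where $v$ lies in the quadric $\sum v_j^2=1$. The vertical tangent bundle along $u$ splits, together with its boundary condition, into $n-1$ line bundles. The $n-2$ summands tangent to the quadric have constant boundary conditions. The last summand is spanned by $x_1\p_{x_1}-n(1+q)\p_q$, with boundary condition
\[
\R\cdot\ii\,\frac{t\,q'(t)}{1+q(t)} .
\]
The function $tq'/(1+q)$ has no zeros on the disc. So all summands have Maslov index zero, and $u$ is regular. Elements of the kernel are determined by their values at $1$, so the evaluation map is also a local diffeomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{thm:example}}
As $\epsilon\to0$, the functions $\epsilon^{-n}f(\epsilon x)$ converge to $g$ on compact sets. Take $\epsilon$ small, and let $\tilde f$ be a very small Morsification of this function. On the rescaled Milnor ball of $f$, it is a Lefschetz fibration over the unit disc, and its fiber over $1$ is a Milnor fiber of $f$.

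The $L_t$ lie in a compact set on which $dg\ne0$. Symplectic parallel transport from $g$ to $\tilde f$ therefore deforms them to a loop of exact graded Lagrangians $\tilde L_t\subset\tilde f^{-1}(t)$. Put $L=\tilde L_1$. The loop identifies $\rho(L)$ with $L$. The spin structure is preserved, since the return map is isotopic to the identity.

Holomorphic sections of $\tilde f$ with boundary on the $\tilde L_t$ stay in a fixed ball, by the maximum principle. Since each $\tilde L_t$ is exact, their energy is uniformly bounded and no bubbling occurs. By compactness and Lemma \ref{lem:sections}, for small $\epsilon$ they form a regular moduli space which evaluation at $1$ maps diffeomorphically to $L$.

Now consider the composite
\[
c:L\xrightarrow{c_\mu}\tau_{V_\mu}L\xrightarrow{c_{\mu-1}}\cdots\xrightarrow{c_1}\tau_{V_1}\cdots\tau_{V_\mu}L\cong\rho(L)
\]
of the morphisms in Seidel's exact triangles. Each $c_i$ counts sections of a Lefschetz fibration with one critical point \cite[Section 17]{S08}. By the gluing and deformation invariance of these counts, $c$ counts sections of $\tilde f$. Under the identification $\rho(L)\cong L$, the class $c\in HF^0(L,L)\cong H_d(L)$ is thus represented by the evaluation map above. So $c=\pm1$ is an isomorphism.

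By exactness of the triangle, $c_\mu$ annihilates every element of $HF^*(V_\mu,L)$. Since $c$ is invertible, $HF^*(V_\mu,L)=0$. Then $c_\mu$ is an isomorphism, and so is $c_1\cdots c_{\mu-1}$. Repeating the argument gives $HF^*(V_i,L)=0$ for all $i$. \qed

\medskip
Since $HF^*(L,L)\cong H^*(L)\ne0$, parts (1) and (2) of Theorem \ref{thm:main} both fail for these singularities.

\end{document}
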